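\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\nb}{\overline{n}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

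\begin{document}

\title[Quintic automorphic induction]{Automorphic Induction from Quintic Extensions\\ of Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a quintic extension of a totally real field, of any signature and with any Galois group. We prove that every Hecke character of $K$ has an automorphic induction, and that every cusp form on $\GL_2$ or $\GL_3$ has a base change to $K$.
\end{abstract}
\maketitle

\part{Introduction}

\section{Summary of Results}

Most of what is known about the automorphy of Galois representations rests on two tools: cyclic base change \cite{Langlands}, \cite{AC}, and the modularity lifting theorems that began with Wiles \cite{Wiles}. Freitas, Le Hung and Siksek \cite{FLS} use both to prove that elliptic curves over real quadratic fields are modular. Their 3--7 switch passes to a totally real quartic extension. It has to be totally real for lifting to apply, and it is because quartic equations are soluble that the result descends. Their theorem has since been extended to other totally real and CM fields \cite{DNS}, \cite{Box}, \cite{CN}, \cite{OpenAI}. A typical quintic extension with a complex place is the first to lie beyond both tools. In this paper we establish automorphic induction and base change for these extensions.

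\bigskip

Let $K/F$ be an extension of number fields of degree $n$. An \textbf{automorphic induction} of a Hecke character $\chi$ of $K$ is an isobaric automorphic representation $\Pi$ of $\GL_n(\A_F)$ with $L(s,\Pi_v)=\prod_{w\mid v}L(s,\chi_w)$ for almost all places $v$. If $\pi$ is a cuspidal representation of $\GL_m(\A_F)$, we write $\pi_K$ for the tensor product of its local base changes, defined by the local Langlands correspondence. A \textbf{base change} of $\pi$ is an automorphic representation that agrees with $\pi_K$ at almost all places.

\begin{thm}\label{thm:ai}
Let $F$ be a totally real field and let $K/F$ be an extension of degree $5$. Then every Hecke character of $K$ has an automorphic induction to $\GL_5(\A_F)$.
\end{thm}

\begin{thm}\label{thm:bc}
Let $K/F$ be as in Theorem~\ref{thm:ai}. Then every cuspidal automorphic representation of $\GL_2(\A_F)$ or $\GL_3(\A_F)$ has a base change to $K$.
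\end{thm}

Theorem~\ref{thm:bc} includes Maass forms. We also obtain insoluble cases of the strong Artin conjecture, with no condition on the complex conjugations.

\begin{thm}\label{thm:artin}
Let $F$ be a totally real field.
\begin{enumerate}
\item[(a)] Let $K/F$ be quintic, with Galois group $A_5$ or $S_5$. Then $\zeta_K(s)/\zeta_F(s)$ is, up to finitely many Euler factors, the $L$-function of a cuspidal representation of $\GL_4(\A_F)$.
\item[(b)] Let $\rho:G_F\to\GL_2(\C)$ be icosahedral, and let $\rho'$ be its conjugate under an automorphism of $\C$ that moves $\sqrt5$. Then $\Sym^4\rho$ and $\rho\otimes\rho'$ are cuspidal automorphic.
\item[(c)] Every representation of $G_F$ that factors through a quotient isomorphic to $A_5$ and has rational character is automorphic.
\end{enumerate}
\end{thm}

For cyclic extensions, the analogues of Theorems~\ref{thm:ai} and~\ref{thm:bc} are in \cite{AC}. Jacquet, Piatetski-Shapiro and Shalika proved automorphic induction of characters \cite{JPSS1} and base change for $\GL_2$ \cite{JPSS2} for non-normal cubic extensions. In degree $5$, Kim \cite{Kim2} induced a cubic character of the quintic field of a modular icosahedral representation, and Calegari \cite{Calegari} proved cases of the Artin conjecture for $S_5$. These results start from totally odd icosahedral representations (see \cite{KW}, \cite{PS}). They therefore concern particular characters, and need every real place of $F$ to have exactly one real place of $K$ above it. Insoluble base change was proved by Dieulefait \cite{Dieulefait} for holomorphic forms over $\Q$, and by Dieulefait and Guill\'an-Rial \cite{DG} for many holomorphic forms over five real quadratic fields. In both cases the extension must be totally real.

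\bigskip

We call a unitary cuspidal representation of $\GL_2(\A_F)$ \textbf{holomorphic} if all its archimedean components are square integrable modulo the centre. We put no parity condition on the weights. The proof of Theorem~\ref{thm:ai} has four steps.
\begin{enumerate}
\item[Step I] (an approximate converse theorem): a Whittaker series that is very nearly invariant under one small unipotent group, on one family of vectors of high frequency, has the Hecke eigenvalues of an automorphic form (Section~\ref{sec:approx}).
\item[Step II] (congruences): holomorphic representations have base changes to totally real fields (Section~\ref{sec:real}).
\item[Step III] (signature switching): a summation formula, in which all extensions of a given degree occur at once, carries base change from totally real fields to fields of any signature (Sections~\ref{sec:orbital}--\ref{sec:switch}).
\item[Step IV] (twisting): to recognize an automorphic form on $\GL_5$ it is enough to twist by holomorphic representations of $\GL_2$ (Section~\ref{sec:five}).
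\end{enumerate}
Step I is used in both of the last two steps. Steps II and III give the following intermediate results. Recall that a supercuspidal representation of $\GL_2$ is \textbf{primitive} if its parameter is not induced from a character. Such representations exist only in residue characteristic $2$.

\begin{thm}\label{thm:real}
Let $F\subseteq K$ be totally real, and let $\pi$ be holomorphic. Then $\pi_K$ is cuspidal automorphic.
\end{thm}

\begin{thm}\label{thm:switch}
Let $F$ be totally real, and let $\pi$ be holomorphic with no primitive local component. For every finite extension $K/F$, the representation $\pi_K$ is either cuspidal automorphic or induced from two unitary Hecke characters.
\end{thm}

We borrow several ideas. Chains of congruences as a route to base change are due to Dieulefait \cite{Dieulefait} and to Dieulefait and Pacetti \cite{DP}, and good dihedral primes are due to Khare and Wintenberger \cite{KW}. Our connectedness argument is a lattice version of Mazur's \cite[Proposition II.10.6]{Mazur}. The orbital integrals in Step III are those of Jacquet and Rallis \cite{JR}. The partial Fourier transforms and Weil representations that act on them were used by W.~Zhang \cite{Zhang1}, \cite{Zhang2} and Beuzart-Plessis \cite{BP}. The difference here is that our local characters come from $\pi$, and do not form a Hecke character. Localized vectors are taken from Nelson and Venkatesh \cite{NV}, and Step IV builds on the converse theorems of Cogdell and Piatetski-Shapiro \cite{CPS1}, \cite{CPS2}.

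We do not prove that the representation $\rho$ of Theorem~\ref{thm:artin} is itself automorphic, nor that a general elliptic curve over $K$ is modular. We comment on these limits in Section~\ref{sec:further}.

\part{Background}

\section{Whittaker Series and Localized Vectors}\label{sec:whit}

Let $k$ be a number field with adeles $\A$, and let $G=\GL_n$ with $n\ge2$. Over every field we write $\psi$ for the standard character of $\A_\Q/\Q$ composed with the trace. Let $\|g\|$ be the usual height on $G(\A)$. Let $Z$ be the centre of $G$, let $N$ be the upper unipotent subgroup, and let $P$ be the stabilizer of the hyperplane $\langle e_1,\dots,e_{n-1}\rangle$. Put
\[
\nb(b)=1+bE_{n,n-1}.
\]

A \textbf{formal representation} is a product $\Pi=\bigotimes\Pi_v$ of irreducible unitary generic representations, almost all unramified, whose central character is trivial on $k^*$. We work with smooth vectors. Let $\lambda$ be the Whittaker functional on $\Pi$, and put
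\[
U(\xi)=\sum_{\gamma\in ZN(k)\backslash P(k)}\lambda(\gamma\xi).
\]
By the gauge estimates for Whittaker functions \cite{CPS1}, \cite{Jacquet}, this converges absolutely and has moderate growth. That is, for each $\xi_\fin$ there are a constant $C$ and a continuous seminorm $p$ on $\Pi_\infty$ with
\[
|U(g(\xi_\infty\otimes\xi_\fin))|\le p(\xi_\infty)\|g\|^C .
\]
The functional $U$ is invariant under $P(k)$, and its Whittaker coefficient is $\lambda$.

A parameter $T$ will run through an unbounded set of real numbers $\ge2$. A quantity that depends on $T$ and on some matrices is \textbf{negligible} if, for all $A$ and $B$, it is $O(T^{-A})$ uniformly when the matrices have height at most $T^B$. Given a finite set $S$ of finite places, we call $g\in G(\A)$ \textbf{small} if its component in $G(k_\infty\times k_S)$ lies in a neighbourhood of $1$. The neighbourhood is independent of $T$, and may be shrunk finitely often.

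For $\tau,X\in M_n(k_\infty)$, let $\langle\tau,X\rangle$ be the derivative of $\psi(t\tr(\tau X))$ at $t=0$. A family $\xi_T\in\Pi_\infty$ is \textbf{localized at $\tau$} if for every continuous seminorm $p$ there is a $C$ such that
\begin{equation}\label{eqn:loc}
p\Bigl(\bigl(X_1-T\langle\tau,X_1\rangle\bigr)\cdots\bigl(X_j-T\langle\tau,X_j\rangle\bigr)\xi_T\Bigr)\ll T^{C+3j/4}
\end{equation}
for all $j\ge0$ and all $X_1,\dots,X_j$ in the Lie algebra. Then $g\xi_T$ is localized at $g\tau g^{-1}$, uniformly for $g$ in a compact subset of $G(k_\infty)$. Here and below, exponents called $C$ do not depend on $j$, although implied constants may.

\section{An Approximate Converse Theorem}\label{sec:approx}

\begin{prop}\label{prop:approx}
Let $F$ be a subfield of $k$, let $S$ be a finite set of finite places of $k$, and let $\Pi$ be a formal representation. Let $\xi_T=\xi_{T,\infty}\otimes\xi_\fin$, where $\xi_{T,\infty}$ is localized. Suppose
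\begin{enumerate}
\item[(i)] $U(\nb(b)g\xi_T)-U(g\xi_T)$ is negligible for $b\in F$ and $g\in G(\A)$ with $\nb(b)$ and $g$ small;
\item[(ii)] $|\lambda(d_T\gamma_0g_T\xi_T)|\gg T^{-C}$ for some fixed $\gamma_0\in P(k)$, some diagonal $d_T\in G(k)$, and some $g_T\in G(\A)$ trivial at $\infty$ and $S$, with $\|d_T\|,\|g_T\|\ll T^C$.
\end{enumerate}
Then there is an isobaric automorphic representation $\Pi'$ with the same infinitesimal character as $\Pi$, and the same supercuspidal support at every finite place outside $S$. Its conductor is bounded in terms of any open compact subgroup that fixes $\xi_\fin$ and consists of small elements.
\end{prop}

We need a lemma. Let $M$ be a standard Levi subgroup of $G$, and let $J$ be a principal congruence subgroup of $M(\A_\fin)$. A family of smooth functions $u_T$ on $M(k)\backslash M(\A)/J$ is \textbf{tame} if there is a $C$ such that
\[
X_1\cdots X_ju_T(g)\ll T^{C+j}\|g\|^C\qquad(\|g\|\le T^B)
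\]
for all $j$ and $B$. By interpolation, the derivatives of a negligible tame family are negligible. Fix a finite set $\Sigma$ of finite places. Let $\cZ_M$ be the tensor product of the centre of the enveloping algebra of $M(k_\infty)$ with the Bernstein centres of $M(k_v)$ for $v\in\Sigma$. It acts on tame families modulo negligible ones.

\begin{lem}\label{lem:quasi}
Suppose a tame family $u_T$ is not negligible, and $\cZ_M$ acts on it by a character $\omega$ modulo negligible families. Then $\cZ_M$ acts by $\omega$ on a representation induced from a cuspidal representation of a Levi subgroup of $M$, whose level is bounded in terms of $J$.
\end{lem}
\begin{proof}
We use induction on the semisimple rank. Suppose first that the constant term of $u_T$ along a proper parabolic subgroup, with Levi factor $M'$, is not negligible. Translate it on the right by suitable elements of the maximal compact subgroup, restrict to $M'(\A)$, and normalize by the modulus character. We get a tame family on $M'$ that is not negligible. The algebra $\cZ_M$ acts on it by $\omega$, through the natural map $\cZ_M\to\cZ_{M'}$. At a fixed level this map is finite. So the family generates a non-zero finite-dimensional $\cZ_{M'}$-module, and we apply the inductive hypothesis to an eigenvector in that module.

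Now suppose all proper constant terms are negligible. The Lie algebra of the centre of $M(k_\infty)$ lies in $\cZ_M$. After a twist, $u_T$ is therefore invariant under the connected split centre up to a negligible error, and its restriction to $M(\A)^1$ is not negligible. Let $\alpha$ be a simple root. On a Siegel set, the difference between $u_T$ and its constant term along the corresponding maximal parabolic is $O(\alpha(g)^{-j}T^{C+Cj}\|g\|^C)$, by the usual integration by parts \cite[I.2.10]{MW}. Hence $u_T$ is negligible on the part of the Siegel set where $\|g\|\ge T^{C_0}$, for some $C_0$.

Cut off smoothly in that region. We get $L^2$ functions of level $J$ whose norms are $\gg T^{-C}$ along a subsequence, and whose images under $z-\omega(z)$ have negligible norm for each $z\in\cZ_M$. Thus $\omega$ lies in the joint spectrum of $\cZ_M$ on $L^2$. By Langlands' spectral decomposition \cite{MW} and Harish-Chandra's finiteness theorem, the representations in this spectrum with bounded infinitesimal character lie in finitely many compact families of induced representations. So $\omega$ is attained in one of these families.
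\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Fix small elements $m_1,\dots,m_r\in\GL_{n-1}(k)\subset P(k)$ whose last rows form an $F$-basis of $k^{n-1}$. Every sufficiently small $\gamma\in G(k)$ can be written as
\[
\gamma=p\prod_i m_i^{-1}\,\nb(b_i)\,m_i,\qquad p\in P(k),\quad b_i\in F,
\]
with all factors small and of height $\ll\|\gamma\|^C$. So (i) shows that
\begin{equation}\label{eqn:allgamma}
U(\gamma g\xi_T)-U(g\xi_T)\ \text{ is negligible for all small }\gamma\in G(k),\ g\in G(\A).
\end{equation}
The quantity in (ii) is a Fourier coefficient of $g\mapsto U(gg_T\xi_T)$ along $\gamma_0^{-1}N\gamma_0$. By strong approximation, the adelic quotient of this group has a relatively compact fundamental domain that consists of small elements. Hence $U(g\xi_T)$ is not negligible for small $g$, however we shrink the neighbourhood.

Choose $\beta_0\ge0$ in $C_c^\infty(G(k_\infty\times k_S))$, equal to $1$ near the identity and with sufficiently small support. Put $\beta(g)=\beta_0(g)\|g_\fin\|^{-C_1}$ with $C_1$ large, and
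\[
u_T(g)=\sum_{\gamma\in G(k)}\beta(\gamma g)\,U(\gamma g\xi_T)\Big/\sum_{\gamma\in G(k)}\beta(\gamma g).
\]
Approximating the entries of $g^{-1}$ gives a $\gamma$ with $\beta_0(\gamma g)=1$ and $\|\gamma\|\ll\|g\|^C$. So the denominator is $\gg\|g\|^{-C}$. By \eqref{eqn:allgamma} and moderate growth, $u_T(g)-U(g\xi_T)$ is negligible for small $g$, and by interpolation so are its derivatives. It follows that $u_T$ is tame and not negligible. For each $\Sigma$ disjoint from $S$, it also follows that $\cZ_G$ acts on $u_T$, modulo negligible families, as it does on $\Pi$.

Apply Lemma~\ref{lem:quasi}. There are only finitely many cuspidal data of bounded level with a given infinitesimal character, so one of them serves for all $\Sigma$.
\end{proof}

\part{Base Change for Holomorphic Forms}

\section{Totally Real Extensions: Proof of Theorem~\ref{thm:real}}\label{sec:real}

We use the following lifting theorem. Let $K$ be totally real, and let $\rho:G_K\to\GL_2(\overline{\Q}_p)$ be unramified almost everywhere, with cyclotomic determinant. Suppose that $\rho$ is potentially semistable with Hodge--Tate weights $\{0,1\}$ above $p$, and that $\rb$ is modular. Then $\rho$ is modular in each of these cases:
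\begin{enumerate}
\item[(L1)] $p$ is odd, $\rb(G_{K(\zeta_p)})$ is irreducible, and if $p=5$ its projective image is not $\PSL_2(\F_5)$ (\cite[Th\'eor\`eme 3.2.2]{BD}; see also \cite[Section 2]{FLS});
\item[(L2)] $p=2$, $\rho$ is potentially crystalline above $2$, and $\rb$ has insoluble image \cite[Theorem 6.1]{Thorne}.
\end{enumerate}
In case (L1), the theorem of Breuil and Diamond also provides a modular lift of $\rb$ with the local types of any given collection of local lifts of this kind.

\begin{lem}\label{lem:connect}
Let $F\subseteq K$ be totally real, with $[F:\Q]$ even. Let $\pi_1$, $\pi_2$ be non-CM Hilbert eigenforms over $F$ of parallel weight $2$, level $1$ and trivial character. If $\pi_1$ has a base change to $K$, then so does $\pi_2$.
\end{lem}
\begin{proof}
Call a form \emph{good} if it has a base change to $K$. This holds if and only if one of its $p$-adic representations is modular over $K$. Let $D_K$ be the discriminant of $K$. Let $L$ be the compositum of the Galois closure of $K$, the field $\Q(\zeta_{30D_K})$, and all quadratic extensions of $F$ unramified outside $2\infty$.

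\medskip
\noindent\emph{Raising the level.} Choose a large prime $t_1$ such that both $\pi_i$ have mod $t_1$ representations with image containing $\SL_2(\F_{t_1})$; see \cite[Lemma 7.1.3]{ACC}. Both cosets of $\PSL_2$ in $\PGL_2$ contain involutions. So by Goursat's lemma some element of $G_L$ inverts $\zeta_{t_1}$ and has trace $0$ in both representations. By Chebotarev it is the Frobenius of a prime $\fq_1$ of $F$ whose residue characteristic $p_1$ splits completely in $L$.

At $\fq_1$ both residual representations have supercuspidal lifts whose tame inertial characters have order $t_1$, as in \cite[Theorem 5.1]{KW}. We replace $\pi_1$, $\pi_2$ by congruent forms of weight $2$ and trivial character that have this same type at $\fq_1$ and are unramified elsewhere. By (L1), goodness is not affected. We now repeat the construction with new primes $t_2$, $\fq_2$, $p_2$, keeping the type at $\fq_1$ and requiring also $p_2\equiv1\pmod{4p_1}$.

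\medskip
\noindent\emph{Congruences.} Fix a prime $\mathfrak{l}\mid3$. Let $\mathcal{X}$ be the set of forms of weight $2$ and trivial character, unramified outside $\mathfrak{l}\fq_1\fq_2$, whose types at $\fq_1$, $\fq_2$ are Galois conjugate to those just chosen. We claim that (L1) or (L2) applies over $K$ to every $p$-adic representation $\rho$ of every member of $\mathcal{X}$.

For $p\ne p_i,t_i$, the restriction of $\rb$ to a decomposition group at $\fq_i$ is irreducible, and its projective image is dihedral of order $2t_i$. As $\fq_i$ splits in $K$, the group $\rb(G_K)$ is irreducible, and the exception at $p=5$ does not occur.

Let $p=2$. If $\rb(G_F)$ were soluble, then $\rb$ would be induced from a quadratic extension unramified outside $2\infty$ and inert at $\fq_1$. This contradicts the choice of $\fq_1$. So the projective image is simple by Dickson's classification, and the image of $G_L$ is a non-trivial normal subgroup of it. Hence $\rb(G_K)$ is insoluble.

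Let $p$ be odd, and suppose $\rb(G_{K(\zeta_p)})$ is reducible. Then $\rb|_{G_K}$ is induced from the quadratic subextension of $K(\zeta_p)/K$, and the primes above $\fq_i$ are inert in that subextension whenever $p\ne p_i,t_i$. Our congruences on $p_1$, $p_2$ exclude this for $p\mid30D_Kp_1p_2$. For other $p$ the subextension is ramified at $p$, so inertia at $p$ has projective image of order $2$. But $p\ge7$ is unramified in $K$ and $\rho$ is Barsotti--Tate. By Fontaine--Laffaille theory that order is at least $p-1$. This proves the claim.

\medskip
\noindent\emph{Connectedness.} Let $\sigma$ be the cuspidal representation of $\PGL_2(\F_{p_1})\times\PGL_2(\F_{p_2})$ given by the chosen types. It stays irreducible on $\SL_2\times\SL_2$. Let $\Lambda$ be a $\Z$-lattice with an action of this group and an invariant positive definite form, such that $\Lambda\otimes\C$ is a sum of conjugates of $\sigma$.

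Consider the totally definite quaternion algebra over $F$ that is split at all finite places. Let $\mathcal{L}_m$ be the lattice of $\Lambda$-valued automorphic forms on it, with trivial central character and principal level $\mathfrak{l}^m$. With the Petersson product, $\mathcal{L}_m$ is positive definite, and it is the orthogonal sum of sublattices indexed by the double cosets. The Hecke operators away from $\mathfrak{l}\fq_1\fq_2$ are self-adjoint and generate a $\Z$-algebra $\mathbb{T}$, whose systems of eigenvalues belong to $\mathcal{X}$. By the claim, goodness is constant on each connected component of $\operatorname{Spec}\mathbb{T}$. So the projector $e$ onto the good forms lies in $\mathbb{T}$, and
\[
\mathcal{L}_m=e\mathcal{L}_m\perp(1-e)\mathcal{L}_m .
\]
A positive definite lattice is uniquely an orthogonal sum of indecomposable sublattices (Eichler, Kneser \cite{Kneser}). Hence $e$ preserves the summand at each double coset.

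Suppose $\pi_1$ is good and $\pi_2$ is not. It follows that $\phi_1(x)\perp\phi_2(x)$ at every point $x$, for all $\sigma$-valued forms $\phi_i$ in $\pi_i$, of any level at $\mathfrak{l}$. By strong approximation, the values $\phi_i(x)$ form a subspace of $\sigma$ stable under $\SL_2\times\SL_2$, and whether it vanishes depends only on the class of the reduced norm of $x$ in a finite class group. If it vanished for some $x$, then $\pi_i$ would be isomorphic to a non-trivial twist of itself. As $\pi_i$ is not CM, both subspaces are all of $\sigma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The theorem is clear for CM forms, so let $\pi$ be non-CM. Let $E/F$ be a CM quadratic extension, and extend the inverse of the central character of $\pi$ to a Hecke character $\nu$ of $E$. Then $\pi_E\otimes\nu$ is cuspidal, regular algebraic and conjugate self-dual. Choose a large prime $\ell$ at which its Galois representation $r$ is Fontaine--Laffaille and has residual image containing $\SL_2(\F_\ell)$. The polarization of $r$ is totally odd \cite[Theorem 2.1.1]{BLGGT}. In dimension $2$ this says that the projectivization of $\overline{r}$ extends to $G_F$, with all complex conjugations non-trivial.

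The obstruction to lifting this extension to a representation $\rb$ with cyclotomic determinant is a Brauer class that is trivial at the real places. So we can choose a soluble totally real extension $F'/F$ of even degree, linearly disjoint from any given field, over which
\begin{itemize}
\item the lift $\rb$ exists, is unramified outside $\ell$, and is trivial at the places above $\ell$;
\item some non-CM elliptic curve defined over $\Q$ has good reduction everywhere.
\end{itemize}
By \cite[Theorem 7.2.1]{Snowden}, $\rb$ has a Barsotti--Tate lift $\rho$ with cyclotomic determinant, unramified outside $\ell$.

Over $F'E$, a twist of $\rho$ is congruent to $r$. Both are polarized and potentially diagonalizable (\cite[Lemma 1.4.3]{BLGGT}, \cite[Lemma 4.4.1]{GK}), with large residual image. By \cite[Theorem 4.2.1]{BLGGT}, one of them is automorphic over $F'E$, or over $KF'E$, if and only if the other is. Hence $\rho$ is modular over $F'$. The elliptic curve is modular over all totally real fields \cite{Dieulefait}, so $\rho$ is modular over $KF'$ by Lemma~\ref{lem:connect}. Thus $r$ is automorphic over $KF'E$, and over $KE$ by soluble descent. By local-global compatibility, $\pi_{KE}$ is cuspidal automorphic.

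This holds for every $E$. By Ramakrishnan's descent criterion \cite[Proposition 3.6.1]{Ram}, a single cuspidal representation over $K$ has base change $\pi_{KE}$ for all but finitely many of the fields $KE$. Every finite place of $K$ splits in infinitely many of them, and a discrete series representation is determined by its base change to $\C$. So this representation is $\pi_K$.
\end{proof}

\section{Orbital Integrals}\label{sec:orbital}

In Sections~\ref{sec:orbital}--\ref{sec:switch} we fix $\pi$ as in Theorem~\ref{thm:switch}.

\subsection{Rational Functions}
Let $\cR_d$ be the variety of rational functions $r=g/f$ in a variable $z$, where $f$ is monic of degree $d$, $\deg g<d$ and $\Res(f,g)\ne0$. Thus $\cR_0$ is a point. We use two sets of coordinates.

If $f$ is separable, let $K_f$ be the \'etale algebra defined by $f$, and let $\theta$ be the class of $z$. Then $r=\tr(\xi/(z-\theta))$ for a unique $\xi\in K_f^*$, namely $\xi=g(\theta)/f'(\theta)$. We write $r=(f,\xi)$.

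If the coefficient $c$ of $z^{d-1}$ in $g$ is non-zero, one step of Euclid's algorithm gives
\begin{equation}\label{eqn:euclid}
r=\frac{c}{z-a-c^{-1}r_1},\qquad r_1\in\cR_{d-1}.
\end{equation}
We write $r=(c,a,r_1)$. This identifies the open set $c\ne0$ with $\mathbb{G}_m\times\mathbb{A}^1\times\cR_{d-1}$. Over a local field we give $\cR_d$ the measure $df\,dg/|\Res(f,g)|$. If $r_1=g_1/f_1$, then $g=cf_1$ and $f=(z-a)f_1-g_1/c$. So this measure is a power of $|c|$ times $dc\,da$ times the measure on $\cR_{d-1}$.

We call $r$ \textbf{generic} if $d=0$, or if $f$ is separable, $c\ne0$ and $r_1$ is generic. The generic points form a dense open subset $\cR_d^\circ$.

\subsection{The Weil Representation}
Fix a place $v$ of $F$ for the rest of this section. For a non-degenerate quadratic form $Q$ over $F_v$, let $N_Q(b)$ be the action of $\nb(b)$ in the Weil representation. It is the Fourier multiplier that multiplies the wave $x\mapsto\psi(Q(x+y)-Q(x)-Q(y))$ by $\psi(-bQ(y))$. We have
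\[
N_{Q\oplus Q'}(b)=N_Q(b)\otimes N_{Q'}(b),\qquad N_{\alpha Q}(b)=N_Q(b/\alpha).
\]

Choose a quadratic \'etale algebra $E$ over $F_v$ and a character $\mu$ of $E^*$ as follows. If $v$ is real or $\pi_v$ is supercuspidal, then $E$ is a field and $\pi_v$ has parameter $\Ind\mu$. Otherwise $E=F_v\times F_v$, and $\pi_v$ is the generic constituent of the principal series of $\mu=(\mu_1,\mu_2)$, ordered so that $|\mu_1/\mu_2|=|\cdot|^s$ with $s\ge0$. Put $\tilde\mu=\mu|\cdot|_E^{1/2}$.

Let $k$ be an \'etale $F_v$-algebra, and let $\cK(k)$ be the Kirillov model of the base change of $\pi_v$ to $k$. It is a space of functions on $k^*$. Take a free $k\otimes E$-module of rank one, with generator $x_0$ and a non-degenerate hermitian norm $q$ with values in $k$. For a Schwartz--Bruhat function $\phi$ on it, put
\begin{equation}\label{eqn:kirillov}
\kappa_\phi(\xi)=\int_{q(\alpha x_0)=\xi}\phi(\alpha x_0)\,\tilde\mu(N_{k\otimes E/E}\,\alpha)\,d\alpha\qquad(\xi\in k^*).
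\end{equation}
The domain of integration is empty or a torsor under the norm one torus. The following facts are in \cite[\S\S1, 3--6]{JL}.
\begin{itemize}
\item Suppose $\pi_v$ is not special. Then $\phi\mapsto\kappa_\phi$ is a continuous $\SL_2(k)$-map from the Weil representation of $q$ to $\cK(k)$. If $v$ is finite, the images for the various $q$ span $\cK(k)$.
\item Suppose $v$ is finite and $\pi_v$ is special. Then the same holds with $\cK(k)$ replaced by the Kirillov space of the full principal series. Inside that space, $\cK(k)$ consists of the functions that are square integrable on $k^*$.
\end{itemize}

\subsection{Definition and Basic Properties}
Let $V$ be a non-degenerate hermitian space of rank $d$ over $E$, and let $H(V)$ be the space of self-adjoint endomorphisms of $V$. Fix an isomorphism $\bigwedge^dV\cong E$. To a pair $(X,x)\in H(V)\times V$ we attach
\[
r(X,x)=\langle(z-X)^{-1}x,x\rangle,\qquad\Delta(X,x)=x\wedge Xx\wedge\dots\wedge X^{d-1}x\in E .
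\]
The Gram matrix of $x,\dots,X^{d-1}x$ is the Hankel matrix of $r(X,x)$. So $r(X,x)\in\cR_d$ if and only if $\Delta(X,x)\in E^*$. In that case $f$ is the characteristic polynomial of $X$, and $r$ determines $(V,X,x)\cong(E[z]/f,z,1)$ up to unique isomorphism. Every point of $\cR_d(F_v)$ arises from some $V$.

For a Schwartz--Bruhat function $\Phi$ on $H(V)\times V$ and $r\in\cR_d(F_v)$, put
\[
O_\Phi(r)=\int_{\mathrm{U}(V)}\Phi(hp)\,\tilde\mu(\Delta(hp))\,dh
\]
if $r=r(p)$ for some $p=(X,x)$, and $O_\Phi(r)=0$ otherwise. When $\pi_v$ is special, we call $\Phi$ \textbf{admissible} if $O_\Phi$ is square integrable. In all other cases every $\Phi$ is admissible.

When $v\nmid2\infty$ and $\pi_v$ and $\psi$ are unramified, the \textbf{basic function} is the characteristic function of the standard lattice. We then normalize measures so that the integral points of $\mathrm{U}(V)=\GL_d$ have volume $1$.

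We shall use the two commuting one-parameter groups
\[
\cA_b=N_{\langle x,x\rangle}(b),\qquad\cB_t=N_{\tr X^2}(t).
\]
The first acts in the variable $x$, and the second in the variable $X$. Both commute with $\mathrm{U}(V)$.

\begin{lem}\label{lem:bounds}
Write $R=\min(1,|\Res(f,g)|)$. If $v$ is finite, then $O_\Phi$ has bounded support and is $O(R^{-C})$. For the basic function it is supported on integral pairs $(f,g)$, and is bounded by $R^{-C}$ with $C$ independent of $v$. If $v$ is real, then for every $A$ there is a Schwartz seminorm $p$ with $|O_\Phi(r)|\le p(\Phi)R^{-C}(1+|f|+|g|)^{-A}$.
\end{lem}
\begin{proof}
The element $h$ is the quotient of the matrices with columns $x,Xx,\dots$ formed at $hp$ and at $p$. We can choose $p$ in its orbit of size polynomial in $|f|$, $|g|$ and $R^{-1}$. Then $h$ and $h^{-1}$ have size polynomial in these quantities and the size of $hp$. The bounds follow, since balls in $\mathrm{U}(V)$ have polynomial volume. For the basic function, the integral is a sum of terms of absolute value at most $1$, indexed by some of the lattices lying between two lattices of index $R^{-1}$.
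\end{proof}

\begin{lem}\label{lem:fibre}
Let $f$ be separable and let $\Phi$ be admissible. Put $\Phi_f(\xi)=O_\Phi(f,\xi)$.
\begin{enumerate}
\item[(a)] $\Phi_f$ lies in $\cK(K_f)$ and depends continuously on $\Phi$. Moreover $\cA_b\Phi$ is admissible, and $(\cA_b\Phi)_f=\nb(b)\Phi_f$.
\item[(b)] If $v$ is finite, the vectors $\Phi_f$ span $\cK(K_f)$ as $V$ and $\Phi$ vary.
\item[(c)] If $\Phi$ is basic and $f$ is integral with unit discriminant, then $\Phi_f$ is the normalized spherical vector.
\end{enumerate}
\end{lem}
\begin{proof}
The $X$ with characteristic polynomial $f$ form finitely many closed orbits. Each such $X$ makes $V$ a hermitian module of rank one over $K_f\otimes E$, with norm $q$ defined by $\tr(\alpha q(x))=\langle\alpha x,x\rangle$ for $\alpha\in K_f$. Then $r(X,x)=(f,q(x))$. The centralizer of $X$ is the norm one torus, and $\Delta(X,\alpha x_0)=N(\alpha)\Delta(X,x_0)$.

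Integrate first over the centralizer. The contribution of the orbit of $X$ to $\Phi_f$ is then an integral, over that orbit, of the functions
\[
\tilde\mu(\Delta(X,x_0))\,\mu(\det h)\,\kappa_{\phi_h},\qquad\phi_h(x)=\Phi(hXh^{-1},hx).
\]
For finite $v$ this is a finite sum. For real $v$ it converges in the Fr\'echet topology, because a point of the orbit has a representative $h$ of polynomial size. As $\langle x,x\rangle=\tr q(x)$, the operator $\cA_b$ acts on $\phi_h$ as $\nb(b)$ does in the Weil representation of $q$. This proves (a) when $\pi_v$ is not special.

Suppose $\pi_v$ is special. Identify $K_{f_1}$ with $K_f$ for $f_1$ near $f$. The same formula shows that $\Phi_f$ is locally constant in $f$. So admissibility makes every $\Phi_f$ square integrable, and $\Phi_f\in\cK(K_f)$. Since $\nb(b)$ is unitary on $\cK(K_f)$, the operator $\cA_b$ preserves the $L^2$ norm of $O_\Phi$. This completes (a).

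For (b), take the product of $\phi(x)$ with the characteristic function of a small neighbourhood of $X$. Its fibre $\Phi_f$ is a non-zero multiple of $\kappa_\phi$, and it is admissible if $\kappa_\phi\in\cK(K_f)$. For (c), the integral $X$ with characteristic polynomial $f$ form one orbit under integral conjugation, and \eqref{eqn:kirillov} is then the usual formula for the spherical vector.
\end{proof}

\begin{lem}\label{lem:slice}
Let $d\ge1$ and $c\in F_v^*$. There are a hermitian space $V_1$ of rank $d-1$, and a linear map $\Phi\mapsto\Phi^c$ to Schwartz--Bruhat functions on $F_v\times H(V_1)\times V_1$, such that
\[
O_\Phi(c,a,r_1)=O_{\Phi^c(a,\cdot)}(r_1),\qquad(\cB_t\Phi)^c=N_{a^2}(t)\,\cA_{ct/2}\,\cB_t\,\Phi^c .
\]
If $\Phi$ is basic and $c$ is a unit, then $\Phi^c$ is the characteristic function of the standard lattice. If $\Phi$ is admissible, then so are all the $\Phi^c(a,\cdot)$, and so is $\cB_t\Phi$.
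\end{lem}
\begin{proof}
If $V$ does not represent $c$, take $\Phi^c=0$. Otherwise fix $x$ with $\langle x,x\rangle=c$, and let $V_1=x^\perp$. Write $Xx=ax+x_1$ with $x_1\in V_1$, and let $X_1$ be the compression of $X$ to $V_1$. The map $X\mapsto(a,X_1,x_1)$ is a linear isomorphism, and
\begin{equation}\label{eqn:hook}
\tr X^2=a^2+\frac2c\langle x_1,x_1\rangle+\tr X_1^2,\qquad\Delta(X,x)=x\wedge\Delta(X_1,x_1).
\end{equation}
The Schur complement formula shows that $r(X,x)$ and $r(X_1,x_1)$ are related by \eqref{eqn:euclid}. Let $\Phi^c(X)$ be the appropriate constant multiple of
\[
\int_{\mathrm{U}(V)/\mathrm{U}(V_1)}\Phi(hXh^{-1},hx)\,\mu(\det h)\,dh,
\]
where $h$ runs through a section of polynomial growth over the sphere of vectors of norm $c$. The first formula follows on integrating over $\mathrm{U}(V_1)$. The integral commutes with $\cB_t$, so the second formula follows from \eqref{eqn:hook}. The statement about basic functions is clear.

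Let $\pi_v$ be special. As $\Phi$ is invariant under scalings of $x$ near $1$, the $L^2$ norm of $O_\Phi(c,a,\cdot)$ is locally constant in $(c,a)$. So it is finite everywhere when $\Phi$ is admissible. The operator $N_{a^2}(t)$ is unitary, and $\cA_{ct/2}$ preserves the $L^2$ norms of orbital integrals. By induction on $d$, so does $\cB_t$.
\end{proof}

\section{A Summation Formula}\label{sec:sum}

Fix a finite place $u$ of $F$. Choose hermitian spaces $V_v$ of rank $d$ for all $v\ne u$. Let $\Phi$ be a finite sum of products of a Schwartz function at infinity with admissible functions at the finite places $v\ne u$, almost all of them basic. For $\varphi\in C_c^\infty(\cR_d^\circ(F_u))$ put
\[
\delta(\varphi,\Phi)=\sum_{r\in\cR_d(F)}\varphi(r)\,O_\Phi(r),
\]
where $O_\Phi$ is the product of the local orbital integrals. By Lemma~\ref{lem:bounds} and the product formula, the sum converges absolutely and is continuous in $\Phi_\infty$. For $b,t\in F$, the operators $\cA_b$ and $\cB_t$ act on such $\Phi$ through all places $v\ne u$.

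Let $U_K$ be the functional of Section~\ref{sec:whit} for $\pi_K$. In the Kirillov model it is summation over $K^*$. For an \'etale algebra, let $U_K$ be the product of the functionals of its factors. By Lemma~\ref{lem:fibre},
\begin{equation}\label{eqn:byf}
\delta(\varphi,\Phi)=\sum_fU_{K_f}(\varphi_f\otimes\Phi_f),\qquad\varphi_f(\xi)=\varphi(f,\xi).
\end{equation}
Up to isomorphism there are only finitely many non-zero functions $\varphi_f$. So for all $b$ close enough to $0$ at $u$, the matrix $\nb(b)$ fixes every one of them, and
\begin{equation}\label{eqn:byf2}
\delta(\varphi,\cA_b\Phi)=\sum_fU_{K_f}\bigl(\nb(b)(\varphi_f\otimes\Phi_f)\bigr).
\end{equation}

Call $K$ \textbf{good} if the conclusion of Theorem~\ref{thm:switch} holds for each of its factors. If $K_f$ is good, then the terms of \eqref{eqn:byf} and \eqref{eqn:byf2} indexed by $f$ are equal. Indeed $\pi_{K_f}$ is realized in a space of automorphic forms. The constant term of this realization factors through the Jacquet module at $u$, so it vanishes on vectors that are compactly supported in the Kirillov model at $u$. On such vectors $U_{K_f}$ is evaluation at the identity.

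\begin{prop}\label{prop:sum}
Suppose all extensions of $F$ of degree less than $d$ are good, and let $\varphi\in C_c^\infty(\cR_d^\circ(F_u))$. There is a neighbourhood of $0$ in $F_u$, depending only on $\varphi$, such that
\[
\delta(\varphi,\cB_t\Phi)=\delta(\varphi,\Phi)
\]
for all $t\in F$ in this neighbourhood, all choices of the $V_v$, and all $\Phi$.
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By linearity we may assume $\varphi(c,a,r_1)=\varphi_1(c)\varphi_2(a)\varphi_3(r_1)$, with $\varphi_1\in C_c^\infty(F_u^*)$, $\varphi_2\in C_c^\infty(F_u)$ and $\varphi_3\in C_c^\infty(\cR_{d-1}^\circ(F_u))$. By Lemma~\ref{lem:slice},
\[
\delta(\varphi,\Phi)=\sum_{c\in F^*}\varphi_1(c)\sum_{a\in F}\varphi_2(a)\,\delta\bigl(\varphi_3,\Phi^c(a,\cdot)\bigr).
\]
Replacing $\Phi$ by $\cB_t\Phi$ applies $N_{a^2}(t)$, $\cA_{ct/2}$ and $\cB_t$ to $\Phi^c$. For $t$ near $0$ at $u$, none of these changes the inner sum. For $N_{a^2}(t)$ this is Poisson summation in $a$, since the same operator at $u$ fixes $\varphi_2$. For $\cA_{ct/2}$ it follows from \eqref{eqn:byf2} in degree $d-1$, where all the algebras are good; note that $c$ stays in a compact subset of $F_u^*$. For $\cB_t$ it is the inductive hypothesis.
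\end{proof}

\noindent\textbf{Remark.} The proposition uses only fields of degree less than $d$, yet $\cB_t$ mixes the fields of degree $d$. It commutes with $\cA_b$, which tests each of those fields separately.

\section{Signature Switching: Proof of Theorem~\ref{thm:switch}}\label{sec:switch}

We use induction on $d=[K:F]$, so that Proposition~\ref{prop:sum} applies. By weak approximation we can choose $\theta\in K$ and $\xi_0\in K^*$ such that $K=F(\theta)$, the point
\[
r_0=\tr\frac{\xi_0}{z-\theta}=\frac{g_0}{f}
\]
is generic, and $f-g_0$ has $d$ distinct real roots at every real place of $F$. The last condition is open and non-empty, because $\xi_0\mapsto g_0$ is a linear bijection onto the polynomials of degree less than $d$.

Let $\varphi$ be the characteristic function of a small compact open neighbourhood of $r_0$ at $u$. Choose $V_\infty$ and $(X_0,x_0)$ with $r(X_0,x_0)=r_0$. Write $xx^*$ for the endomorphism $\langle\cdot,x\rangle x$. The characteristic polynomial of $X_0+x_0x_0^*$ is $f(1-r_0)=f-g_0$. So $X_0+x_0x_0^*$ lies in the open set $H^+\subset H(V_\infty)$ of elements with distinct real eigenvalues at every real place.

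Let $\cN$ be the closed space of those $\Phi_\infty$ for which
\[
\delta(\varphi,\cA_b\Phi)=\delta(\varphi,\Phi)
\]
for all $b$ as in \eqref{eqn:byf2} and all choices of data at the finite places other than $u$.

\begin{lem}\label{lem:N}
\begin{enumerate}
\item[(a)] $\cN$ contains every function supported in $H^+\times V_\infty$.
\item[(b)] $\cN$ is stable under $\cB_t$ for all $t\in F_\infty$.
\item[(c)] Let $\Phi_\infty\in\cN$, and let $\xi$ be a vector of $\pi_K$ with components $(\Phi_\infty)_f$ at $\infty$ and $\varphi_f$ at $u$. Then $U_K(\nb(b)\xi)=U_K(\xi)$ for all $b$ as in \eqref{eqn:byf2}.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), only totally real algebras contribute to \eqref{eqn:byf} and \eqref{eqn:byf2}. These are good by Theorem~\ref{thm:real}.

For (b), first let $t\in F$ be as in Proposition~\ref{prop:sum}. Then $\cB_t$ preserves $\delta$, commutes with $\cA_b$, and permutes the test functions at the finite places. So its archimedean component preserves $\cN$. Such $t$ are dense in $F_\infty$, and $\cB_t$ is strongly continuous.

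For (c), multiply the test function at one finite place by the characteristic function of a shrinking neighbourhood of $f$. By absolute convergence, in the limit only the term indexed by $f$ remains in \eqref{eqn:byf} and \eqref{eqn:byf2}. Now use Lemma~\ref{lem:fibre}(b).
\end{proof}

Let $T$ run through the positive integers that are close to $1$ at $u$. Take $a\in C_c^\infty(K_\infty)$ with small support and $a(0)=1$. In the Kirillov model of $\pi_{K,\infty}$, put
\[
\kappa_T(\xi)=\psi(\theta\xi)\,a\bigl(T^{1/4}(\xi/T-\xi_0)\bigr).
\]
In this model the upper nilpotent elements act by multiplication by linear forms in $\xi$, and the diagonal ones by Euler operators. The lower nilpotent elements act by quadratic polynomials in the Euler operators divided by coordinates of $\xi$. So the second factor of $\kappa_T$ is localized at $\xi_0E_{21}$. The first factor is the action of $1+\theta E_{12}$. Hence $\kappa_T$ is localized at a point $\tau$ with $\tau_{21}=\xi_0$ and $\tau_{11}=\theta\xi_0$.

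\begin{lem}\label{lem:packet}
For $g\in\GL_2(K_\infty)$ near $1$ there are $\Psi_T\in\cN$ such that $(\Psi_T)_f-g\kappa_T$ is negligible in every seminorm, uniformly in $g$.
\end{lem}
\begin{proof}
Consider families of smooth functions that are supported in a fixed compact set and bounded by a power of $T$. Call such a family \emph{$\epsilon$-slow} if its Fourier transform is $O((T|\eta|)^{-A})$ for $|\eta|\ge\epsilon T$, for every $A$. By non-stationary phase, this property survives multiplication by a fixed smooth function, and a fixed change of coordinates, once $\epsilon$ is multiplied by a constant that depends only on the coordinates. Fix a small $\epsilon>0$.

Take $a_0\in C_c^\infty(K_\infty^*)$ equal to $1$ near $\xi_0$, with small support, and then take $g$ very near $1$. Put $\kappa'_T(\xi)=a_0(\xi/T)(g\kappa_T)(\xi)$ and $\xi_1=(g\tau g^{-1})_{21}$. For each $j$ we can write $1-a_0(\xi)=|\xi-\xi_1|^{2j}b_j(\xi)$, where $b_j$ has an integrable and rapidly decreasing Fourier transform. Multiplication by $b_j(\xi/T)$ is then an average of upper unipotent operators. So \eqref{eqn:loc} shows that $g\kappa_T-\kappa'_T$ is negligible. Applying \eqref{eqn:loc} to the Euler operators shows that
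\[
\xi\mapsto\psi(-T\theta\xi)\,\kappa'_T(T\xi)
\]
is $\epsilon$-slow.

Near $(X_0,x_0)$ the space $H(V_\infty)\times V_\infty$ has coordinates $(h,\theta',\xi)$. Here $h$ is near $1$ in $\mathrm{U}(V_\infty)$, the pair $(\theta',\xi)\in K_\infty^2$ is near $(\theta,\xi_0)$, and $r(X,x)=\tr(\xi/(z-\theta'))$. In particular $\langle Xx,x\rangle=\tr(\theta'\xi)$. Take a bump function $\beta(h,\theta')$ of small support with $\int\beta(h,\theta)\,dh=1$. Define $\Phi_T$ by
\[
\Phi_T(X,\sqrt Tx)=\psi(T\langle Xx,x\rangle)\cdot\frac{\beta(h,\theta')\,\psi(-T\theta\xi)\,\kappa'_T(T\xi)}{\tilde\mu(\Delta(X,\sqrt Tx))}.
\]
Then $(\Phi_T)_f=\kappa'_T$. The second factor is $O(\epsilon)$-slow, and is supported within $\epsilon$ of $(X_0,x_0)$.

For fixed $x$, the function $\Phi_T(\cdot,\sqrt Tx)$ is thus, up to a negligible error, a superposition of waves $\psi(2\tr XY)$ with $Y=\frac T2(x_0x_0^*+O(\epsilon))$. The operator $\cB_{2/T}$ multiplies such a wave by $\psi(-\frac2T\tr Y^2)$, and so displaces $X$ by $\frac2TY$. By non-stationary phase, $\cB_{2/T}\Phi_T$ is negligible in the Schwartz topology outside the region
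\[
X=X_0+x_0x_0^*+O(\epsilon).
\]
For small $\epsilon$ this region lies in $H^+$. So $\cB_{2/T}\Phi_T$ differs negligibly from a function $\Psi'_T$ supported in $H^+\times V_\infty$. By Lemma~\ref{lem:N}, the function $\Psi_T=\cB_{-2/T}\Psi'_T$ lies in $\cN$. It differs negligibly from $\Phi_T$, and we conclude by the continuity in Lemma~\ref{lem:fibre}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
We apply Proposition~\ref{prop:approx} to $\pi_K$, with $k=K$ and with $S$ the set of places above $u$. We take $\kappa_T$ at $\infty$, $\varphi_f$ at $u$, and vectors with Whittaker value $1$ elsewhere. Condition (i) follows from Lemmas~\ref{lem:N}(c) and~\ref{lem:packet} and the moderate growth of $U_K$. Condition (ii) holds with $\gamma_0=1$ and $d_T=\diag(T\xi_0,1)$, and with $g_T$ equal to $d_T^{-1}$ away from $\infty$ and $u$.

We obtain an isobaric representation $\Pi'$. By strong multiplicity one it does not depend on $u$. So it has the supercuspidal support of $\pi_K$ at every finite place, and the same infinitesimal character.

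At a finite place, a generic representation is determined by its supercuspidal support. At an infinite place, the two entries of the infinitesimal character differ by a non-zero integer. The only irreducible generic representation with this infinitesimal character and with exponents less than $1/2$ is the component of $\pi_K$. If $\Pi'$ is cuspidal, it follows that $\Pi'\cong\pi_K$. Suppose instead that $\Pi'=\nu_1\boxplus\nu_2$. The unramified places show that the $\nu_i$ have exponents less than $1/2$ in absolute value. The infinite places then show that they are unitary, and again $\Pi'\cong\pi_K$.
\end{proof}

\part{Quintic Extensions}

\section{Holomorphic Twists on $\GL_5$: Proof of Theorem~\ref{thm:ai}}\label{sec:five}

We may assume that $\chi$ is unitary. Let $\Pi_v$ be the tempered representation of $\GL_5(F_v)$ with parameter $\bigoplus_{w\mid v}\Ind\chi_w$. Then $\Pi=\bigotimes\Pi_v$ is a formal representation. We shall verify the hypotheses of Proposition~\ref{prop:approx} with $k=F$, taking for $S$ the set of places above $2$. At these places, \emph{small} will mean integral and congruent to $1$ modulo the maximal ideal.

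Let $\pi$ be holomorphic with no primitive component. As $K$ has a real place, Theorem~\ref{thm:switch} shows that $\pi_K$ is cuspidal. Therefore
\begin{equation}\label{eqn:nice}
L(s,\Pi\times\pi)=L(s,\pi_K\otimes\chi)
\end{equation}
is entire, is bounded in vertical strips, and satisfies the functional equation with the local Rankin--Selberg factors. This is the only global property of $\Pi$ that we use.

\subsection{The Test Vector}
Define $\tau\in M_5(\Z)$ by
\[
\tau e_2=e_4,\qquad\tau e_4=e_1-2e_2+e_4,\qquad\tau e_1=e_3,\qquad\tau e_3=e_5,\qquad\tau^5e_2=0 .
\]
The vectors $e_2,\tau e_2,\dots,\tau^4e_2$ form a basis of $\Z^5$, so the last condition determines $\tau e_5$. Let $\gamma_0\in P(\Z)$ send this basis to the standard one. Then $\gamma_0\tau\gamma_0^{-1}=\tau_0:=\sum E_{i+1,i}$.

The block of $\tau$ on $\langle e_2,e_4\rangle$ has characteristic polynomial $z^2-z+2$. We have chosen it because its roots are not real and are distinct modulo $2$.

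Fix a large integer $m$, and let $T$ run through the large elements of $2^{-2m}(1+2^m\Z)$. Put $d_T=\diag(T^4,T^3,T^2,T,1)$. The functional $\lambda\circ d_T$ transforms under $N$ by $\psi_T(n)=\psi(T\tr\tau_0n)$. We define $\gamma_0\xi_T$ place by place.
\begin{itemize}
\item At infinity, write $\Pi_\infty$ as a quotient of a principal series. Take the image of the function $w_0n\mapsto\psi_T(n)\,a(T^{1/4}\log n)$ on the open Bruhat cell, where $a\ge0$ is a bump function. The Lie algebra acts by first order differential operators, so this family is localized at $\tau_0$. On functions supported in the open cell, $\lambda$ is a non-zero multiple of the Jacquet integral \cite{CHM}. So the value of $\lambda\circ d_T$ on our vector is $\gg T^{-C}$.
\item For $v\mid2$, let $J_v$ be the principal congruence subgroup of level $2^m$. We take a vector on which $J_v$ acts by $y\mapsto\psi(T\tr\tau_0y)$, and on which $\lambda\circ d_T$ is non-zero. Neither condition depends on $T$. To construct it \cite{Rodier}, start from a vector with non-zero Whittaker value, apply $d_T^{-1}$, and average over $N\cap J_v$ against $\psi_T^{-1}$. How large $m$ must be depends only on the conductor of $\Pi_v$.
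\item At other places we take vectors with Whittaker value $1$, almost all of them spherical.
\end{itemize}
Then $\xi_{T,\infty}$ is localized at $\tau$. Condition (ii) of Proposition~\ref{prop:approx} holds, with $g_T$ equal to $\gamma_0^{-1}d_T^{-1}\gamma_0$ away from $2\infty$.

\subsection{Fourier Coefficients}
Let $Q$ be the stabilizer of the line $\langle e_1\rangle$. Put
\[
U^*(\xi)=\sum_{\gamma\in ZN(F)\backslash Q(F)}\lambda(\gamma\xi),\qquad D=U-U^*.
\]
The functional $U^*$ is invariant under $Q(F)$ and has moderate growth. So $D$ is invariant under $(P\cap Q)(F)$.

Let $Y$ be a unipotent subgroup, let $\ell$ be a $Y(F)$-invariant functional, and let $\alpha\in M_5(F)$ define a character of $Y$. We write
\[
\ell_{Y,\alpha}(\xi)=\int_{Y(F)\backslash Y(\A)}\ell(y\xi)\,\psi\bigl(-\tr\alpha(y-1)\bigr)\,dy .
\]
Write $y_{ij}(s)=1+sE_{ij}$. Let $R$ be the unipotent radical of $P\cap Q$. The matrix $T\tau$ gives it the character $\psi(T(y_{13}+y_{35}))$. This is stabilized by the copy of $\GL_2$ that acts on $\langle e_2,e_4\rangle$.

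\begin{lem}\label{lem:bessel}
For small $g$, the function $\phi(h)=D_{R,T\tau}(hg\xi_T)$ is negligible on compact subsets of $\SL_2(\A)$.
\end{lem}
\begin{proof}
Let $w$ and $w^*$ be the permutation matrices that send $(e_2,e_4,e_1,e_3,e_5)$ and $(e_1,e_3,e_5,e_2,e_4)$ to the standard basis. Put $d=\diag(T,1,1,1,T^{-1})$. For $U$, integrate over the fifth column, expand along the third column, and unfold the resulting sum against the integral over $y_{12}$, $y_{14}$. For $U^*$, do the same with rows. This gives
\begin{align*}
U_{R,T\tau}(\xi)&=\sum_{\gamma\in N_2(F)\backslash\GL_2(F)}\int_{\A^2}\lambda\bigl(w\gamma\,y_{12}(s)y_{14}(t)\,d\xi\bigr)\,ds\,dt,\\
U^*_{R,T\tau}(\xi)&=\sum_{\gamma\in N_2(F)\backslash\GL_2(F)}\int_{\A^2}\lambda\bigl(w^*\gamma\,y_{25}(s)y_{45}(t)\,d\xi\bigr)\,ds\,dt .
\end{align*}
The integrands decrease rapidly in $(s,t)$, because of their equivariance under the third column and the third row. By the gauge estimates, both expressions give rapidly decreasing functions on $\SL_2(F)\backslash\SL_2(\A)$. Their $L^2$ norms at $g(\xi_\infty\otimes\xi_\fin)$ are bounded by $(T\|g\|)^Cp(\xi_\infty)$, for a continuous seminorm $p$.

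We claim that $\phi$ is orthogonal to the restriction of every holomorphic $\pi$. Suppose first that $\pi$ has no primitive component. Integrate the two expressions over $\GL_2(F)\backslash\GL_2(\A)$ against a cusp form in $\pi$ times $|\det|^{s-1/2}$. The first converges for large $\operatorname{Re}s$, and the second for large $-\operatorname{Re}s$. They unfold to products of the local integrals on the two sides of the functional equation for $\GL_5\times\GL_2$, in the form with one row of unipotent integration on each side (\cite[Theorem 2.7]{JPSS3} with $j=1$, and \cite{Jacquet}). By \eqref{eqn:nice} they continue to the same entire function, which is bounded in vertical strips. This holds for all twists of $\pi$. Mellin inversion in the determinant now proves the claim, as in \cite{CPS1}.

Suppose next that $\pi_v$ is supercuspidal for some $v\mid2$. Under $J_v\cap\GL_2$, the vector $g\xi_T$ transforms by the character attached to a block of $Tg\tau g^{-1}$. After division by $T$, this block has eigenvalues $0$ and $1$ modulo $v$. So the character contains a split fundamental stratum, and no supercuspidal representation contains one \cite[\S14.2]{BH}. The claim holds in this case too.

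Every cusp form on $\SL_2$ is a sum of restrictions of cusp forms on $\GL_2$ \cite{LL}. For a real place $v$, let $\Omega_v$ be the Casimir operator of $\SL_2$, normalized to be $k(k-2)$ on the discrete series of weight $k$. It is $\le0$ on every other irreducible unitary representation. By the claim, the spectral measure of $\phi$ is supported where $\Omega_v\le0$ for some $v$.

On the other hand, $g\xi_T$ is localized at a point whose block on $\langle e_2,e_4\rangle$ is elliptic. So there are numbers $c_v$, bounded below by a positive constant, such that $(\Omega_v-c_vT^2)^jg\xi_T$ has seminorms $O(T^{C+7j/4})$. Hence
\[
\|\phi\|_2\le\sum_v(c_vT^2)^{-j}\,\bigl\|(\Omega_v-c_vT^2)^j\phi\bigr\|_2\ll(T\|g\|)^CT^{-j/4}
\]
for every $j$. The same applies to derivatives of $\phi$, and Sobolev's inequality finishes the proof.
\end{proof}

We also need to know where Fourier coefficients are concentrated. Let $\ell$ have moderate growth and let $g$ be small. The Lie algebra of $Y(F_\infty)$ acts on $\ell_{Y,\alpha}$ through $\alpha$. So \eqref{eqn:loc} gives
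\[
\ell_{Y,\alpha}(g\xi_T)\ll(T\|g\|)^C\,\bigl(T^{-3/4}\,|\alpha-Tg_\infty\tau g_\infty^{-1}|_Y\bigr)^{-j},
\]
where $|\cdot|_Y$ is the norm of the restriction to that Lie algebra. Invariance at the finite places shows that the coefficient vanishes unless $\alpha|_Y$ has denominator $\ll\|g\|^C$. It also vanishes unless $\alpha/T$ and $\tau$ are congruent on $Y$ modulo each prime above $2$. The estimates are uniform under rational conjugations of height bounded by a power of $T$. We conclude:
\begin{enumerate}
\item[$(*)$] In a Fourier expansion at $g\xi_T$, we may keep only the terms for which $\alpha/T$ is near $\tau|_Y$ at $\infty$ and $S$, with negligible error. The number and the heights of these terms are $\ll(T\|g\|)^C$.
\end{enumerate}

Let $Y_1$ be the unipotent radical of the stabilizer of the flag $\langle e_1\rangle\subset W$, where $W=\langle e_1,e_2,e_3\rangle$. The matrix $T\tau$ gives it the character $\psi(T(y_{13}+y_{24}+y_{35}))$.

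\begin{lem}\label{lem:Y1}
For small $g$, the coefficient $D_{Y_1,T\tau}(g\xi_T)$ is negligible.
\end{lem}
\begin{proof}
Let $Y_2\subset Y_1$ be the subgroup on which $y_{34}=0$. The coefficient along $Y_1$ is the integral of $D_{Y_2,T\tau}(y_{34}(s)g\xi_T)$ over $F\backslash\A$. We choose a relatively compact fundamental domain on which $y_{34}(s)$ is small. So it is enough to treat $Y_2$.

Expand $D_{Y_2,T\tau}$ along $y_{45}$. Together $Y_2$ and $y_{45}$ generate the group $Y_3$, which is the product of $R$ and $y_{24}$. Since $[y_{34}(s),y_{45}(t)]=y_{35}(st)$, the term of frequency $c\in F$ equals
\[
D_{Y_3,T\tau}\bigl(y_{34}(c/T)\,g\xi_T\bigr).
\]
As $\tau_{54}=0$, by $(*)$ we need only the terms for which $y_{34}(c/T)$ is small. Each of them is a Fourier coefficient along $y_{24}\subset\SL_2$ of a function as in Lemma~\ref{lem:bessel}.
\end{proof}

\subsection{End of the Proof}
Translating $U$ and $U^*$ by rational matrices gives a functional $U_H$ for each rational hyperplane $H$, and a functional $U^*_L$ for each rational line $L$. Each is invariant under the rational stabilizer of its subspace. For $b\in F$ we have $U\circ\nb(b)=U_H$, where $H=\nb(b)^{-1}\langle e_1,\dots,e_4\rangle$. Note that $H$ contains $W$. Let $\nb(b)$ and $g$ be small.

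The functional $U_H$ is invariant under the rational points of the vector group $\Hom(F^5/W,W)$, whose characters are indexed by $A\in\Hom(W,F^5/W)$. By $(*)$, in the expansion of $U_H(g\xi_T)$ we need only those $A$ for which $A/T$ is near the map
\[
e_1\mapsto0,\qquad e_2\mapsto e_4,\qquad e_3\mapsto e_5 .
\]
Such an $A$ is surjective, and its kernel is a line $L$. Let $Y_L$ be the unipotent radical of the stabilizer of the flag $L\subset W$. It stabilizes $H$, and the extensions of $A$ to characters of $Y_L$ are indexed by $B\in\Hom(L,W/L)$. Expanding again, we need only those $B$ for which $B/T$ is near $e_1\mapsto e_3$. Thus, up to a negligible error,
\begin{equation}\label{eqn:expand}
U_H(g\xi_T)=\sum_{A,B}(U_H)_{Y_L,(A,B)}(g\xi_T),
\end{equation}
where the range of summation does not depend on $b$.

For each term we choose a new basis, writing $A'=A/T$ and $B'=B/T$:
\begin{itemize}
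\item $e'_1\in L$ has first coordinate $1$;
\item $e'_3\in\langle e_2,e_3\rangle$ lifts $B'e'_1$, and $e'_5\in\langle e_4,e_5\rangle$ lifts $A'e'_3$;
\item $e'_4\in H\cap\langle e_4,e_5\rangle$ has fourth coordinate $1$;
\item $e'_2\in\langle e_2,e_3\rangle$ satisfies $A'e'_2=e'_4$.
\end{itemize}
Each $e'_i$ is near $e_i$. So the rational matrix $\gamma$ with $\gamma e'_i=e_i$ is small, and its height is polynomially bounded. It moves $L$, $W$ and $H$ to standard position, and moves the character $(A,B)$ to $T\tau$. Hence
\[
(U_H)_{Y_L,(A,B)}(g\xi_T)-(U^*_L)_{Y_L,(A,B)}(g\xi_T)=D_{Y_1,T\tau}(\gamma g\xi_T),
\]
which is negligible by Lemma~\ref{lem:Y1}. We may therefore replace $U_H$ by $U^*_L$ on the right of \eqref{eqn:expand}. The resulting sum does not depend on $b$. Comparing with $b=0$ proves condition (i) of Proposition~\ref{prop:approx}, and Theorem~\ref{thm:ai} follows.\qed

\medskip

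\noindent\textbf{Remark.} Write $\Pi(\chi)$ for the automorphic induction. The proof shows that it has the supercuspidal support of $\Pi_v$ at every finite $v\nmid2$. It also shows that its conductor at the places above $2$ is bounded in terms of that of $\chi$. The cuspidal constituents of $\Pi(\chi)$ are unitary, since their Satake parameters have absolute value $1$.

\section{Proofs of Theorems~\ref{thm:bc} and~\ref{thm:artin}}

\begin{proof}[Proof of Theorem~\ref{thm:bc}]
Let $\sigma$ be a unitary cuspidal representation of $\GL_m(\A_F)$, with $m=2$ or $3$. Let $\chi$ run through the unitary Hecke characters of $K$ that are unramified above $2$, and let $\Pi$ be the formal induction of $\chi$. The representations $\Pi$ and $\Pi(\chi)$ have the same central character, and their conductors above $2$ are bounded independently of $\chi$.

Fix a Hecke character $\eta$ of $F$ of finite order that is highly ramified above $2$. Then $\sigma\times\Pi\otimes\eta$ and $\sigma\times\Pi(\chi)\otimes\eta$ have the same $\gamma$-factor at every finite place. Away from $2$ this is because $\gamma$-factors depend only on supercuspidal supports. Above $2$ it is stability \cite{JS2}.

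We claim that the products of the archimedean $\gamma$-factors also agree. For a character $\mu_v$ of $F_v^*$, let $r_v(\mu_v)$ be the ratio of the $\gamma$-factors of $\Pi_v\otimes\mu_v$ and $\Pi(\chi)_v\otimes\mu_v$. Compare the functional equation of $\Pi(\chi)\otimes\mu$ with Hecke's for $\chi\cdot(\mu\circ N)$. We find $\prod_{v\mid\infty}r_v(\mu_v)=1$ for every Hecke character $\mu$ that is highly ramified above $2$. The archimedean components of the unitary such $\mu$ are dense in the unitary dual of $F_\infty^*$. So the identity holds for all tuples $(\mu_v)$, by analytic continuation. Each archimedean $\sigma_v$ is a constituent of a principal series, and the claim follows from the multiplicativity of $\gamma$-factors.

The ramification of $\eta$ ensures that $L(s,\sigma\times\Pi(\chi)\otimes\eta)$ is entire. So the partial $L$-function of $\sigma_K\otimes\chi\cdot(\eta\circ N)$ is entire of finite order, and the completed one satisfies the expected functional equation. The missing local factors, and their duals, have no poles for $\operatorname{Re}s\ge1/2$, because $\sigma_v$ is unitary and generic. Hence the completed $L$-function is entire, and it is bounded in vertical strips by Phragm\'en--Lindel\"of.

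For $\GL_2$ and $\GL_3$, these properties for all twists by characters unramified in a fixed finite set imply that the representation is automorphic outside that set (\cite[Theorem 2]{CPS1}, \cite[Theorem 2]{CPS2}). We apply this to $\sigma_K\otimes(\eta\circ N)$ and untwist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:artin}]
Suppose an Artin representation $r$ matches an isobaric representation $\boxplus\,\sigma_i^{m_i}$ at almost all places. The $\sigma_i$ are unitary. Comparing the poles at $s=1$ of the Artin and Rankin--Selberg $L$-functions \cite{JS1} gives $\sum m_i^2=\langle r,r\rangle$. It also shows that the trivial character occurs $\langle r,1\rangle$ times.

For (a), we have $\Ind1=1\oplus r_4$ with $r_4$ irreducible. So $\Pi(1)=1\boxplus\Pi_4$ with $\Pi_4$ cuspidal.

For (b), let $K$ be the fixed field of $A_4\subset A_5$. Then $\rho\otimes\rho'$ is a twist of $r_4$. Also $\Sym^4\rho$ is a twist of the irreducible representation $r_5$ induced from a cubic character of $A_4$. Both are automorphic by Theorem~\ref{thm:ai}, and cuspidal by the first paragraph.

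For (c), a representation of $A_5$ with rational character is a sum of copies of $1$, $r_4$, $r_5$ and $\bigwedge^2r_4$. The last is automorphic by Kim's exterior square lift \cite{Kim1}.
\end{proof}

\part{Further Directions}

\section{Elliptic Curves and Remaining Cases}\label{sec:further}

Let $E$ be a modular elliptic curve over a totally real field $F$. By \cite{FLS} this may be any elliptic curve over a real quadratic field. For $K/F$ as in Theorem~\ref{thm:artin}(a), the quotient $L(E/K,s)/L(E/F,s)$ agrees up to finitely many Euler factors with a Rankin--Selberg $L$-function on $\GL_2\times\GL_4$. So the analytic rank of $E$ over $K$ is at least its analytic rank over $F$, as the conjecture of Birch and Swinnerton-Dyer predicts.

Our method says nothing about a general elliptic curve defined over $K$. The summation formula of Section~\ref{sec:sum} needs one representation $\pi$ over $F$ that serves for all the fields $K_f$ at once.

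Theorem~\ref{thm:artin} also stops short of the icosahedral representation $\rho$ itself. The characters of $\rho$ and $\rho'$ are distinguished by Frobenius elements of projective order $5$, and these primes are inert in the quintic field. To separate them along these lines one would need Theorem~\ref{thm:bc} for sextic extensions. The argument of Section~\ref{sec:five} would then call for twists by $\GL_3$.

\end{document}
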